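\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}\newcommand{\TT}{\mathbb T}
\newcommand{\mA}{\mathbb A}\newcommand{\mO}{\mathcal O}\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}\newcommand{\mK}{\mathcal K}\newcommand{\mN}{\mathcal N}
\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}\newcommand{\bM}{\mathbf M}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\SSu}{SS}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
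\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The plectic conjecture in higher rank]{The plectic conjecture for compact Shimura varieties of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For compact unitary Shimura varieties of any signature in at least three variables, and for all but finitely many primes $p$, we show that the $p$-adic \'etale cohomology complex lifts canonically to the full plectic reflex Galois group, as conjectured by Nekov\'a\v r--Scholl. The result holds at every level, with integral or torsion coefficients, and without localization. For other compact Shimura varieties of abelian type and higher rank, with compact centre, we deduce the same statement from the existence of automorphic Galois representations. The main point is that the reducible locus has codimension at least two in completed homology.
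\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\neq\QQ$ be a totally real field, $H$ a connected reductive group over $F$, and $(G,X)$ a Shimura datum with $G=\mathrm{Res}_{F/\QQ}H$. Write $\mu$ for the Hodge cocharacter, $E$ for the reflex field, and $\Sh_K$ for the Shimura variety of neat level $K$ over $\overline\QQ$, of dimension $d$. The plectic Galois group $\mathrm{Aut}_F(F\otimes_\QQ\overline\QQ)$ acts on conjugacy classes of cocharacters of $G$. The stabilizer $\Gamma$ of the class of $\mu$ is the \emph{plectic reflex Galois group}. It contains $\Gal_E$, and is a product of wreath products of Galois groups with symmetric groups. Nekov\'a\v r and Scholl \cite[Conj.~6.1]{NS} conjectured that the \'etale cohomology complex of $\Sh_K$ lifts canonically and functorially from $\Gal_E$ to $\Gamma$.

The function field analogue is a theorem of Li-Huerta \cite{LH1}. Over number fields most of the known results are local: partial Frobenii and local plectic actions were constructed in \cite{Nek,Lee,LH2,DHKZ}. For Hilbert modular varieties, Jiang and Pan \cite{JP} constructed an action of $\Gamma$ on the locally analytic completed cohomology in middle degree, localized at a strongly irreducible Galois representation satisfying a condition on its Sen weights.

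We treat groups of higher rank. Hypothesis (R) below says that automorphic representations of $H$ of sufficiently general weight have their expected Galois representations. It is stated precisely in \S\ref{ss-plectic}, together with a finite set $S_0$ of bad primes.

\begin{thm}\label{thm-main}
Assume that $(G,X)$ is of abelian type, that $H^{\mathrm{ad}}$ is absolutely simple, anisotropic and not of type $A_1$, that $G(\RR)$ has compact centre, and that \textup{(R)} holds. There is a constant $p_0$, depending only on the root datum of $G_{\overline\QQ}$, with the following property. Let $p>p_0$ be a prime at which $G$ is unramified, let $K$ be any neat level, and let $A$ be a finite $p$-primary abelian group with a continuous action of $K$.
\begin{enumerate}
\item The complex of $\Gal_E$-modules $R\Gamma(\Sh_K,A)$ has a canonical lift to the derived category of discrete $\ZZ_p[\Gamma]$-modules.
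\item The lift is functorial in $A$ and compatible with pull-backs, traces and translations by $G(\mA_f)$, hence with all Hecke operators.
\item Suppose that $\ell\notin S_0\cup\{p\}$ and $K=K^\ell K_\ell$, where $K_\ell$ is hyperspecial and acts trivially on $A$. Then the action of $\Gamma$ on $H^*(\Sh_K,A)$ is unramified at $\ell$, and each partial Frobenius element at $\ell$ is a root of its Hecke polynomial.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-unitary}
The conclusions hold unconditionally if $H$ is the unitary group of a Hermitian space of dimension $n\geq3$ for a CM extension of $F$, definite at some real place and indefinite at another, the signatures being otherwise arbitrary.
\end{cor}

\begin{rmk}
Passing to limits in $A$ and $K$ gives plectic structures on the cohomology of all automorphic $\ZZ_p$- and $\QQ_p$-local systems, and on integral completed cohomology in every degree. For the compact Shimura varieties attached to $\mathrm{SO}(n,2)$, $n\geq3$, hypothesis (R) is proved in \cite{Shin} assuming the twisted weighted fundamental lemma.
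\end{rmk}

\begin{rmk}
We do not treat non-compact varieties, type $A_1$, or the finitely many excluded primes. Nor do we prove functoriality in the Shimura datum, which is also predicted in \cite{NS}.
\end{rmk}

Our starting point is the method of \cite{JP}. Classical forms of general weight are dense in the middle completed homology $M$, and they give a pseudocharacter of $\Gamma$ over the Hecke algebra. Wherever its restriction to $\Gal_E$ is irreducible, every element of $\Gamma$ is a Hecke-linear combination of elements of $\Gal_E$, and therefore acts. The problem is to cross the reducible locus, which contains the endoscopic cohomology and may contain all the maximal ideals. We prove that \emph{the reducible locus has codimension at least two in $M$, measured over the Iwasawa algebra} (Theorem~\ref{thm-rigid}). The action of $\Gamma$ then extends to the reflexive hull of $M$, as in Hartogs' theorem.

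To get this bound we compute the Sen polynomial near the boundary of the deformation space in two ways. On the automorphic side it is the infinitesimal character. Its leading term is the characteristic polynomial of a pencil $x+t\phi(x)$, where $x$ lies in the singular support of the module and $\phi$ is Frobenius. This is irreducible for $x$ outside codimension two. On the Galois side, a representation which is reducible modulo $p$ has reducible leading term.

It remains to pass from $M$ to all of the cohomology. At Taylor--Wiles primes, the cohomology outside the middle degree is killed by a fixed polynomial in the diamond operators. This allows us to recover $R\Gamma(\Sh_K,A)$ by a functor from the reflexive hulls at all tame levels.

Section~\ref{sec-sen} contains the Galois estimate and Section~\ref{sec-iw} the codimension bound. The plectic action is constructed in middle degree in Section~\ref{sec-mid}, and in general in Section~\ref{sec-all}.

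\emph{Notation.} We fix $\overline\QQ\subset\overline\QQ_p$, and put $k=\overline\FF_p$ and $\breve\ZZ_p=W(k)$. The valuation $v$ satisfies $v(p)=1$. Galois representations and pseudocharacters are continuous. We always take $p_0$ larger than the order of the Weyl group.

\section{Sen polynomials near the boundary}\label{sec-sen}

Let $L/\QQ_p$ be a finite extension and $L_\infty=L(\mu_{p^\infty})$. Call $L$ \emph{large} if $L_\infty/L$ is a totally ramified $\ZZ_p$-extension and $e(L/\QQ_p)\geq3p$. Every $L$ has a large finite extension. Assume that $L$ is large, let $\gamma$ be a generator of $\Gal(L_\infty/L)$, and let $L_m$ be the layer of degree $p^m$. In this section the implied constants are independent of $m$, $j$, $\mK$ and $\rho$.

\begin{lem}\label{lem-TS}
For $m\gg0$, every $x\in\widehat L_\infty$ can be written as $y+(\gamma-1)z$ with $y\in L_m$, $z\in\widehat L_\infty$ and $v(y),v(z)\geq v(x)-O(p^{-m})$.
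\end{lem}

\begin{proof}
Let $\mathbf E_L\subset\widehat L_\infty^\flat$ be the field of norms. The Tate--Sen conditions \cite[Prop.~4.2.1]{BC}, reduced modulo $p$, give such a decomposition in $\widehat L_\infty^\flat$, with $y\in\varphi^{-m_0}\mathbf E_L$ for a fixed $m_0$ and a bounded loss of valuation. Applying $\varphi^{m_0-m}$ gives one with $y\in\varphi^{-m}\mathbf E_L$ and loss $O(p^{-m})$. Modulo elements of valuation $\geq1/p$, the integers of $\widehat L_\infty^\flat$ and of $\widehat L_\infty$ are identified, and those of $\varphi^{-m}\mathbf E_L$ are carried into those of $L_m$. Now scale $x$ by $L^\times$ so that $\frac1{3p}\leq v(x)\leq\frac2{3p}$. We obtain the decomposition up to an error of valuation $\geq v(x)+\frac1{3p}$, and we iterate.
\end{proof}

Let $\mK$ be a complete discretely valued extension of $L$. The characteristic polynomial of the Sen operator of $\rho:\Gal_L\to\GL_N(\mK)$ has coefficients in $\mK\otimes_{\QQ_p}L$. We map them to $\mK$ and call the result the Sen polynomial of $\rho$.

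\begin{prop}\label{prop-sen}
Fix $1\leq N_1<N<p$ and $\epsilon>0$. For all sufficiently large $j$ the following holds, for every $\mK$. Suppose that for all $g\in\Gal_L$ we have $v(\rho(g)-1)\geq\epsilon p^{-j}$, and the lower left $(N-N_1)\times N_1$ block of $\rho(g)$ has valuation $\geq\epsilon$. Then there are a root $\theta$ of the Sen polynomial and an element $\theta'$ of degree $\leq N_1$ over $\mK$ such that $v(\theta-\theta')>-j$.
\end{prop}

\begin{proof}
Define a submultiplicative valuation $v'$ on $M_N(\mK\widehat\otimes\CC_p)$ by subtracting $\epsilon/2$ from the valuation of the lower left block. Put $\eta=\epsilon p^{-j}/2$, so that $v'(\rho(g)-1)\geq2\eta$. By almost \'etale descent \cite[\S3.2]{BC}, $\rho$ is cohomologous to a cocycle on $\Gal(L_\infty/L)$ whose value $U$ at $\gamma$ satisfies $v'(U-1)\geq\eta$.

Choose $m=j+O(1)$ so that the loss in Lemma~\ref{lem-TS} is at most $\eta/3$. Using an orthogonal basis of $\mK$ over $\QQ_p$, we may apply that lemma to matrices. Suppose that $U=1+U_1+U_2$, where $U_1$ is defined over $\mK\otimes L_m$, $v'(U_1)\geq2\eta/3$ and $v'(U_2)\geq b\geq\eta$. Write $U_2=y+(\gamma-1)z$. Then $(1-z)^{-1}U\gamma(1-z)=1+(U_1+y)+U_2'$ with $v'(U_2')\geq b+\eta/3$. Iterating, we may assume that $U$ has integral entries in $\mK\otimes L_m$, and that its lower left block $U''$ has valuation $\geq\epsilon/2$. The Sen operator is then
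\[
\frac{\log\mN(U)}{p^m\log\chi_{\mathrm{cyc}}(\gamma)},\qquad \mN(U)=U\gamma(U)\cdots\gamma^{p^m-1}(U).
\]

Put $U'=U-U''$, which is block triangular. For $1\leq r\leq N$, expansion of the product gives
\[
\tr\mN(U)^r-\tr\mN(U')^r=\sum_{\emptyset\neq I\subset\ZZ/rp^m}x_I,
\]
where $x_I$ is the trace of the term having $U''$ in the positions $I$. Cyclicity of the trace gives $\gamma x_I=x_{I+1}$. Let $p^b$ be the $p$-part of the order of the stabilizer of $I$ under translation. Then $v(x_I)\geq p^b\epsilon/2$ and $x_I\in\mK\otimes L_{m-b}$, and the sum over the orbit of $I$ is an integer multiple of $\mathrm{Tr}_{L_{m-b}/L}(x_I)$. By Tate's trace estimate \cite[\S3.1]{Tate}, this sum has valuation at least $p^b\epsilon/2+m-b-O(1)\geq m-O(1)$.

By Newton's identities, the characteristic polynomials of $\mN(U)$ and $\mN(U')$ agree up to valuation $m-O(1)$. The first diagonal block of $\mN(U')$ is conjugate to its image under $\gamma$, so its characteristic polynomial is defined over $\mK\otimes L$. Map everything to $\mK$, and let $\alpha'$ be an eigenvalue of that block. It is a unit of degree $\leq N_1$ over $\mK$, and $v(\alpha-\alpha')\geq m/N-O(1)$ for some eigenvalue $\alpha$ of $\mN(U)$. Divide $\log\alpha$ and $\log\alpha'$ by $p^m\log\chi_{\mathrm{cyc}}(\gamma)$ to get $\theta$ and $\theta'$. Then $v(\theta-\theta')\geq j/N-j-O(1)$.
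\end{proof}

\section{Iwasawa modules and the reducible locus}\label{sec-iw}

\subsection{Main result}
In this section $G$ is a reductive group over $\ZZ_p$, with Lie algebra $\g$ and Weyl group $W$, whose root system is non-empty and has no component $A_1$. Let $K=\exp(p^a\g)$ with $a\geq1$, and $\Lambda=\ZZ_p[[K]]$. The distribution algebra $D(K)$ is a domain, flat over $\Lambda$ \cite{ST}. The \emph{codimension} of a finitely generated $\Lambda$-module $M$ is the least $i$ with $\Ext^i_\Lambda(M,\Lambda)\neq0$. If $M$ is $p$-torsion free, it equals the codimension of the singular support $\SSu(M/p)\subset\g_k^*$, the support of the associated graded module.

Let $\mu$ be a minuscule cocharacter whose class is defined over a finite unramified extension $E_p$ of $\QQ_p$, and let $N=|W\mu|$. Let $P(Y)$ be the polynomial over the centre of $U(\g\otimes E_p)$ with Harish-Chandra image $\prod_{\nu\in W\mu}(Y+\nu+\kappa)$, for a fixed $\kappa\in\QQ$. Its symbol is the invariant polynomial $P_0(Y;x)$ in $x\in\g^*$ which restricts to $\prod_\nu(Y+\nu)$ on $\mathfrak t^*$.

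Let $R$ be a complete semi-local Noetherian $\ZZ_p$-algebra with finite residue fields and radical $\m$. Let $\mathfrak G$ be a profinite group with a homomorphism $\Gal_{E_p}\to\mathfrak G$, and $\psi:\mathfrak G\to R$ a pseudocharacter of dimension $N$. It has a Sen polynomial with coefficients in $\mO((\mathrm{Spf}R)^{\mathrm{rig}})\otimes E_p$, compatible with specialization \cite[\S2.2]{JP}. Fix an open subgroup $\Delta\subset\mathfrak G$. Let $J\subset R$ be the ideal of the closed subset of $\mathrm{Spec}\,R$ where $\psi|_\Delta$ is not absolutely irreducible.

\begin{thm}\label{thm-rigid}
Let $p>p_0$, where $p_0$ depends only on the root datum. Let $M$ be a finitely generated $p$-torsion free $\Lambda$-module with a commuting continuous action of $R$. Suppose that the coefficients of $P$ and those of the Sen polynomial of $\psi$ act in the same way on $D(K)\otimes_\Lambda M\otimes E_p$. Then every $R\otimes\Lambda$-subquotient of $M$ killed by $J$ has codimension at least two.
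\end{thm}

\subsection{Pencils}
Let $\disc$ be the invariant polynomial on $\g^*$ which restricts to the product of all coroots. Call a pair $(x,x')$ of geometric points of $\g^*$ \emph{good} if $\disc(x+tx')$ has at least $\deg(\disc)-3$ simple non-zero roots $t$. This is an open condition. Let $\phi$ be the Frobenius of $\g_k^*$, and let $\Omega\subset\g_k^*$ be the $\phi$-stable open set of those $x$ for which $(x,\phi x)$ is good.

\begin{lem}\label{lem-pencil}
Let $p>p_0$.
\begin{enumerate}
\item If $(x,x')$ is a good pair of $k$-points, then $P_0(Y;x+tx')$ is irreducible over $k(t^{1/e})$ for every $e\geq1$.
\item The complement of $\Omega$ has codimension at least two.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $h\in\mathfrak t^*\otimes\overline{k(t)}$ with the same invariants as $x+tx'$. It is regular, so it generates a Galois extension of $k(t^{1/e})$ with group $W'\subset W$. At a place above a simple root $t_0\neq0$, exactly one pair of coroots $\pm\alpha$ vanishes on $h$. The ramification index of $k(t^{1/e})$ at $t_0$ is a power of $p$, hence odd. So the inertia group at this place is $\{1,s_\alpha\}$, and $s_\alpha\in W'$. It follows that $\prod_{s_\alpha\in W'}\alpha(h)\in k[t^{1/e}]$ is divisible by every such $t-t_0$. Its degree in $t$ is at most its number of factors. Hence at most one pair $\pm\alpha$ has $s_\alpha\notin W'$. Such a pair would be preserved by all other reflections, and would form a component $A_1$. Thus $W'=W$, and the elements $\nu(h)$ are permuted transitively. They are distinct: if $\nu-\nu'\neq0$ vanished on $h$, then so would its $W$-translates, whose span contains a coroot.

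(2) We may assume that $\g$ is semisimple. We first show in characteristic zero that, for $x'$ outside a closed set $Z$ of codimension $\geq2$, the $x$ with $(x,x')$ bad have codimension $\geq2$.

The hypersurface $\mathcal X=\{\disc=0\}\subset\mathbb P(\g^*)=\mathbb P^r$ is reduced. It has no linear component, since no hyperplane is $G$-stable. Outside codimension three its points have multiplicity $\leq2$. Indeed, by Kostant the adjoint quotient is smooth outside codimension three, and discriminants of rank two have double points. For a line $l$, let $n(l)$ be $\deg\mathcal X$ minus the number of simple points of $l\cap\mathcal X$. A general plane contains only finitely many lines with $n(l)\geq3$, because a reduced plane curve has finitely many bitangents, flexes and tangents through singular points. So these lines have codimension $\geq2$ in the Grassmannian.

Call $x'$ exceptional if such lines have codimension $\leq1$ among the lines through $x'$. Exceptional points are not dense, by a dimension count. Suppose they are dense in an irreducible hypersurface $\mathcal Y$, which is then $G$-stable. The incidence variety of points on lines with $n(l)\geq3$ has dimension $\leq2r-3$, and its part over $\mathcal Y$ has dimension $\geq(r-1)+(r-2)$. So a whole component lies over $\mathcal Y$. Then $\mathcal Y$ is a cone over each of its general points, hence a hyperplane, which is impossible.

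Let $Z$ be the closure of the set of exceptional points, singular points of $\mathcal X$, and vertices of components of $\mathcal X$. If $x'\notin Z$ and $(x,x')$ is bad, then either $n(\overline{xx'})\geq3$, or $n(\overline{xx'})=2$ and $x\in\mathcal X$. By Bertini, the second case confines $x$ to the intersection of $\mathcal X$ with a proper cone with vertex $x'$. Both cases have codimension $\geq2$, as claimed.

Stratify the bad pairs with $x'\notin Z$ so that each stratum is smooth over its image under the second projection, of relative dimension $\leq\dim\g-2$. All this spreads out to characteristic $p>p_0$. Suppose that the graph of $\phi$ over a reduced subvariety $V$ lies in a stratum. At a smooth point its tangent space is $T_xV\times0$, which is vertical. Hence $\dim V\leq\dim\g-2$. Since $\phi^{-1}Z$ also has codimension $\geq2$, we are done.
\end{proof}

\subsection{Microlocalization}
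Let $u$ be a new central variable. For an integer $c\geq2$, let $\mO_c$ be the $u$-adic completion of $\breve\ZZ_p[u,t]/(p-u^ct)$. There are inclusions $\mO_c\to\mO_{c+1}$, $t\mapsto ut$. The union $\mE^\dagger=\bigcup\mO_c[1/p]$ is the bounded Robba ring, a henselian discretely valued field with residue field $k((u))$. Let $\mE$ be its completion. Let $\mK_c$ be the completed fraction field of $\mO_c$ for the $u$-adic valuation $v_c$. Its residue field is $k(t)$, and $v_c(p)=c$.

A finite extension $\mE'$ of $\mE^\dagger$ has a rank two valuation $w$, with $w(p)=(1,0)$ and $w(u)=(0,1)$. It descends to $\mathrm{Frac}\,\mO_c$ for $c\gg0$. Write $\mK_c'$ for its base change to $\mK_c$.

\begin{lem}\label{lem-ext}
Let $e=[\mE':\mE^\dagger]$. For $c\gg0$, $\mK'_c$ is a field whose residue field lies in $k(t^{1/e})$. If $w(x)=(\alpha,\beta)$, then $v_c(x)=\alpha c+\beta$ for $c\gg0$.
\end{lem}

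\begin{proof}
Both $\mE^\dagger$ and $k((u))$ are defectless, so the value group of $w$ contains $\ZZ^2$ with index $e$. Up to a Teichm\"uller factor, $x^e=p^{e\alpha}u^{e\beta}(1+s)$ with $w(s)>0$. For $c\gg0$ the lower coefficients of the minimal polynomial of $s$ have $v_c>0$. So in any factor of $\mK_c'$ the leading term of $x$ is a constant times $t^\alpha u^{\alpha c+\beta}$. As $(\alpha,\beta)$ runs through the $e$ cosets, these terms are linearly independent over $k(t)[u^{\pm1}]$. Hence there is only one factor, and they form a basis of its graded field.
\end{proof}

Choose a basis $e_i$ of $\g$, and put $X_i=(\exp(p^ae_i)-1)/u$. Let $\mD_c$ be the $\Lambda$-algebra of series $\sum a_\alpha X^\alpha$ with $a_\alpha\in\mO_c$ tending to zero. By \cite[\S4]{ST}, $\mD_c/u$ is the commutative ring $k[\g^*][t]$, and $D(K)$ maps to $\mD_c\widehat\otimes\mK_c$. For a principal open set $U\subset\g^*_k$, Ore localization modulo each power of $u$ gives a Noetherian $u$-adically complete ring $\mD_c(U)$, with reduction $k[U][t]$. Put
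\[
A_0=k[U],\qquad A_1^\circ=\mD_c(U)/t,\qquad A_2^\circ=\varprojlim_s\mD_c(U)[1/u]/p^s,
\]
and $A_1=A_1^\circ[1/u]$, $A_2=A_2^\circ[1/p]$. These rings are independent of $c$. The ring $A_i$ is an algebra over the field $\mathbb K_i$, where $\mathbb K_0=k$, $\mathbb K_1=k((u))$ and $\mathbb K_2=\mE$. For $i=1,2$ we have $A_i^\circ/\varpi=A_{i-1}$, with $\varpi=u,p$ respectively.

We use the following standard facts, as in \cite{AW}. Reducing lattices once or twice defines the support in $U$ of a finitely generated $A_i$-module, and its multiplicities at the generic points of the support. They are independent of the lattices and additive in exact sequences. A module with empty support is zero, and shrinking $U$ is exact. Finally $A_1$ is flat over $\Lambda/p$. So if $M$ is $p$-torsion free, $A_2^\circ\otimes_\Lambda M$ is a lattice with support $\SSu(M/p)\cap U$.

The next lemma is a two-step variant of the affinoid Quillen lemma of \cite{AW}.

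\begin{lem}\label{lem-quillen}
Let $V$ be a finitely generated $A_i$-module, and let $z\in\End(V)$ be transcendental over $\mathbb K_i$. Then some $f\in\mathbb K_i[z]$ is injective but not surjective. If $i=2$, we may take $f\in\mE^\dagger[z]$.
\end{lem}

\begin{proof}
Since $V$ is Noetherian, it suffices to find infinitely many pairwise coprime $f$ which are not surjective. For $i=0$, the support of $V$ over $k[U][z]$ dominates the $z$-line, and the $z-a$ will do.

Let $i\geq1$. Dividing by torsion, we may assume that $V\neq0$ is torsion free over $\mathbb K_i[z]$. Let $\eta$ be a generic point of its support, of multiplicity $m$. We may shrink $U$ around $\eta$, and all inclusions below are meant near $\eta$. Every non-zero $f\in\mathbb K_i[z]$ is then invertible. Fix a lattice $V^\circ$, and put
\[
\sigma(f)=\lim_j\tfrac1j\max\{b: f^jV^\circ\subset\varpi^bV^\circ\}<\infty .
\]
This is a power-multiplicative valuation. If $f$ preserves no lattice, each step of the chain $V_j=V^\circ+\dots+f^jV^\circ$ has positive multiplicity. Then $V_{bm+1}\not\subset\varpi^{-b}V^\circ$ for every $b$, so $\sigma(f)\leq-1/m$. Thus $\sigma(f)\geq0$ if and only if $f$ preserves a lattice. Applying this gap to the elements $f^j\varpi^b$ shows that $\sigma$ takes values in $\frac1{m!}\ZZ$.

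Let $B=\{\sigma\geq0\}$, and let $\tilde B=B/\{\sigma>0\}$, a reduced ring. We claim that some $f\in B$ is transcendental over $\mathbb K_{i-1}$ on the reduction of a lattice which it preserves. Otherwise $\tilde B$ is a union of finite products $\prod\kappa_s$ of finite extensions of $\mathbb K_{i-1}$. Lifts of generators of such a product preserve a common lattice, and each $\kappa_s$ acts on a non-zero quotient of its own direct summand of the reduction. That quotient has multiplicity $\geq[\kappa_s:\mathbb K_{i-1}]$: either $\kappa_s=k$, or $\kappa_s$ is totally ramified over $k((u))$ and we use a lattice stable under its integers. Hence $\dim\tilde B\leq m$. The graded ring of $\sigma$ is then a finite product of graded fields, so $B/\varpi B$ is finite dimensional. As $\mathbb K_i$ is complete and $B$ is separated, $\mathbb K_i[z]$ is finite dimensional. This contradiction proves the claim.

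By induction, we may replace $f$ by a polynomial in $f$ which is injective but not surjective on the reduction of the lattice. Its cokernel on the lattice is non-zero and $\varpi$-torsion free, so $f$ is not surjective on $V$. The same is true after a small change in the coefficients. So we may take $f\in\mE^\dagger[z]$ if $i=2$, and use the elements $f+\varpi^b$, $b\geq1$.
\end{proof}

For a finitely generated $\mD_{c_0}(U)$-module $V$ and $c\geq c_0$, let $V_c$ be the quotient of $\mD_c(U)\otimes V$ by its $p$-power torsion.

\begin{lem}\label{lem-flat}
For $c\gg0$ we have $V_c/u=\bar V[t]$, for a $k[U]$-module $\bar V$ independent of $c$. Hence $V_c$ has a topological basis over $\mO_c$, which is also one of $A_2\otimes V$ over $\mE$.
\end{lem}

\begin{proof}
We may assume that $V$ is $p$-torsion free. Then $V_{c_0+b}$ is the completion of $V[t']\subset V[1/u]$, where $t'=t/u^b$. If $u^b$ kills the $u$-power torsion of $V/t$, then $V[t']/t'$ is the quotient of $V/t$ by that torsion. So we may assume that $(t,u)$ is a regular sequence on $V$. Then $V[t/u]=V[Y]/(uY-t)$ has the same property, and its reduction is $(V/(t,u))[Y]$. Finally, lift a $k$-basis of $\bar V$.
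\end{proof}

\begin{prop}\label{prop-select}
Let $V$ be as above, with $A_2\otimes V\neq0$. Suppose that $R$ acts on $V$, and that $\m^bV\subset uV$ for some $b$. After replacing $V$ by a quotient with $A_2\otimes V\neq0$, there is a finite extension $\mE'$ of $\mE^\dagger$ which acts on $\varinjlim V_c[1/p]$, such that $R$ acts through a homomorphism $y:R\to\mE'$.
\end{prop}

\begin{proof}
Let $z_1,\dots,z_s$ be topological generators of $R$. There is a non-zero $f\in\mE^\dagger[Y]$ such that $f(z_1)$ is not surjective on $A_2\otimes V$. If $z_1$ is transcendental, this is Lemma~\ref{lem-quillen}. Otherwise the powers of $z_1$ are linearly dependent over $\mE$. By Lemma~\ref{lem-flat} they are matrices over $\mO_c$, so they are dependent over $\mE^\dagger$. Clear denominators, replace $V$ by $V/f(z_1)V$, and repeat with $z_2,\dots,z_s$. The algebra $\mE^\dagger[z_1,\dots,z_s]$ now acts through a finite dimensional quotient. Dividing by one of its maximal ideals, we make it a field $\mE'$. Finally, every element of $R$ is an entrywise limit of polynomials in the $z_i$. Lying in the span of finitely many given matrices is a closed condition, so $R$ maps to $\mE'$.
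\end{proof}

\subsection{Proof of Theorem \ref{thm-rigid}}
Suppose that a subquotient $M'$ killed by $J$ has codimension $\leq1$. We may assume that it is either $p$-torsion free or killed by a power of $p$.

\emph{Step 1.} We construct a module $V$ over an open subset of $\Omega$, such that $A_2^\circ\otimes V$ is a non-zero lattice and $J$ is nilpotent on its reduction modulo $p$.

If $M'$ is $p$-torsion free, then $\SSu(M'/p)$ meets $\Omega$ by Lemma~\ref{lem-pencil}. Take $V=\mD_2(U)\otimes M'$ for a suitable $U\subset\Omega$.

In the other case, $M'$ is a subquotient of some $M/p^s$, by Artin--Rees. So over the skew field of fractions of $\Lambda/p$, the module $M/p$ with its $R$-action has a simple constituent killed by $J$. The finitely many simple constituents have prime annihilators. Choose $h\in J$ outside those annihilators which do not contain $J$. By Fitting's lemma, for small $U\subset\Omega$ we have $A_1\otimes M=V_1\oplus V_2$, where $V_1\neq0$, $J$ is nilpotent on $V_1$, and $h$ is invertible on $V_2$. Adjoin a central variable $X_0$, that is, replace $K$ by $K\times\ZZ_p$ and $U$ by $U\times\mA^1$. Put
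\[
V=(\mD_2(U\times\mA^1)\otimes_\Lambda M)/(u^bX_0-h),\qquad b\gg0 .
\]
Modulo $p$, the operator $u^bX_0-h$ is bijective on the part coming from $V_2$. On the part coming from $V_1$ it is injective but not surjective. So $V$ is as required.

\emph{Step 2.} Apply Proposition~\ref{prop-select} to $V$. We obtain $y:R\to\mE'$ with $v(y(R))\geq0$ and $v(y(J))>0$. For all large $c$ we also have $v_c(y(R))\geq0$ and $v_c(y(\m^b))\geq1$. Below we enlarge $\mE'$ when necessary.

Let $\rho:\mathfrak G\to\GL_N(\mE')$ be the semisimple representation with trace $y\circ\psi$. By non-degeneracy of the trace form, its entries are fixed linear combinations of finitely many functions $g\mapsto y(\psi(gg_i))$. So they are continuous functions with values in a finitely generated $R$-module. In particular $\rho$ preserves a lattice for $v$. Since $v(y(J))>0$, the reduction of $\rho|_\Delta$ is reducible. Choose a basis in which it is block upper triangular.

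Apply Lemma~\ref{lem-ext} to generators of the $R$-modules spanned by all the entries, and by the lower left entries on $\Delta$. It shows that the former have $v_c$ bounded below independently of $c$, and the latter have $v_c\geq\epsilon c$ for some $\epsilon>0$, for all large $c$. By continuity there is a large field $L\supset E_p$ such that $\Gal_L$ maps to $\Delta$ and $v_c(\rho(g)-1)\geq1$ on $\Gal_L$, for all large $c$. We may assume $L\subset\mE'$. Now take
\[
c=p^{j+1}-p^j,\qquad j\gg0 .
\]
Then Proposition~\ref{prop-sen} applies to $\rho$ over $\mK_c'$, whose $p$-adic valuation is $v_c/c$. Let $Q$ be the Sen polynomial. We get a root $\theta$ of $Q$, and an element $\theta'$ of degree $<N$ over $\mK'_c$, with $v_c(\theta-\theta')>-jc$.

\emph{Step 3.} For this $c$ exactly two terms of $\log(1+uX_i)$ are dominant. (Such radii were used by Sorgdrager \cite{Sor} to compute symbols of Casimir operators.) With $\lambda=u^{p^j}/p^{j+a}$ we have
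\[
\lambda^{-1}e_i\equiv X_i^{p^j}+t^{-1}X_i^{p^{j+1}}\pmod u .
\]
Since $v_c(\lambda)<-jc$, lower order terms in $U(\g)$ do not contribute for large $j$. So the coefficients of $\lambda^{-N}P(\lambda Y)$ preserve the unit ball of $V_c\widehat\otimes\mK_c$. On its reduction $\bar V\otimes k(t)$ they act as the coefficients of $P_0(Y;\phi^jX+t^{-1}\phi^{j+1}X)$.

By the hypothesis and the flatness of $D(K)$, they also act as the coefficients of $\lambda^{-N}Q(\lambda Y)$, which are scalars in $\mK'_c$. These scalars are therefore integral. Every polynomial relation over $k(t)$ among their residues holds on the support of $\bar V$. Evaluate at a $k$-point of that support, lying over $x\in\Omega$. We find that $\lambda^{-N}Q(\lambda Y)$ reduces to $P_0(Y;\phi^jx+t^{-1}\phi^{j+1}x)$. This is irreducible over the residue field of $\mK'_c$, by Lemmas~\ref{lem-pencil} and~\ref{lem-ext}. But it has as a root the common residue of $\theta/\lambda$ and $\theta'/\lambda$, whose degree is less than $N$. This is a contradiction. \qed

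\section{Completed homology in middle degree}\label{sec-mid}

We return to the setting of Theorem~\ref{thm-main}. The varieties $\Sh_K$ are smooth and projective, and $K$ acts freely on the tower above $\Sh_K$.

\subsection{The plectic reflex Galois group}\label{ss-plectic}
Let $\Sigma=\Hom(F,\overline\QQ)$, and write $\mu=(\mu_\tau)_{\tau\in\Sigma}$. Extend each $\tau$ to $\overline F$, so that $\mu_\tau$ becomes a class of cocharacters of $H_{\overline F}$. We can arrange that any two of these classes are either equal or not Galois conjugate. Let $\mu_j$ be the distinct classes, $\Sigma=\bigsqcup\Sigma_j$ the corresponding partition, $F_j$ the field of definition of $\mu_j$, and $d_j$ the dimension of its flag variety. Then
\[
\Gamma=\prod_j\Gal_{F_j}^{\Sigma_j}\rtimes S_{\Sigma_j}.
\]
A \emph{partial Frobenius element} is a Frobenius element at a place $w$ of $F_j$, placed in one factor $\Gal_{F_j}$. Its \emph{Hecke polynomial} is the one attached to $(H_{F_{j,w}},\mu_j)$, with coefficients in the spherical Hecke algebra of $H$. It is the characteristic polynomial of the Satake parameter in the minuscule representation given by $\mu_j$, scaled by $(\mathrm Nw)^{d_j/2}$. We normalize it as in the Eichler--Shimura relation below. The sign of $\mu$ depends on conventions and plays no role.

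\smallskip\noindent\textbf{Hypothesis (R).}
There are a finite set $S_0$ of primes, containing those where $G$ ramifies, and a proper Zariski closed set of infinitesimal characters, with the following property. Let $\xi$ be an irreducible algebraic representation of $G_{\overline\QQ_p}$ whose infinitesimal character $(\lambda_\tau)$ lies outside this set, and let $\pi$ contribute to $H^d(\Sh_K,\xi)$. Then there are representations $\rho_{\pi,j}$ of $\Gal_{F_j}$ over $\overline\QQ_p$ such that:
\begin{itemize}
\item if $\pi$ is spherical at $\ell\notin S_0\cup\{p\}$, then $\rho_{\pi,j}$ is unramified above $\ell$, and the characteristic polynomials of Frobenius are the Hecke polynomials of $\pi$;
\item at a $p$-adic embedding of $F_j$ above $\tau$, its Hodge--Tate weights are the numbers $d_j/2+\langle\nu,\lambda_\tau\rangle$, for $\nu$ in the Weyl orbit of the corresponding conjugate of $\mu_j$.
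\end{itemize}
\smallskip

For unitary groups, base change \cite[Cor.~5.3]{Lab} and \cite{CH} give an $n$-dimensional representation of the Galois group of the CM field, and the $\rho_{\pi,j}$ are Tate twists of its exterior powers. So Corollary~\ref{cor-unitary} follows from Theorem~\ref{thm-main}.

Let $r_\pi=\bigotimes_j\rho_{\pi,j}^{\otimes\Sigma_j}$, with the symmetric groups permuting the factors. It is a representation of $\Gamma$ of dimension $N=|W\mu|$. The trace of $r_\pi(g)$ is a product of traces of the $\rho_{\pi,j}$, one for each cycle of $g$ on $\Sigma$. The same formula holds for the representation of the $L$-group attached to $\mu$. So the Frobenius polynomials of $r_\pi|_{\Gal_E}$ are the Hecke polynomials of $(G,\mu)$. We use the \emph{Eichler--Shimura relation} \cite[\S1.4]{DHKZ}: for $p\nmid|\pi_0(Z_G)|$ and sufficiently small level, these Hecke polynomials annihilate Frobenius on $H^*(\Sh_K,\ZZ/p^s)$, at places of $E$ prime to $p$ where $K$ is hyperspecial.

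\subsection{A density result}
Fix a tame level $K^p$, and a principal congruence subgroup $K_p$ such that $K=K^pK_p$ is neat. Let $\Lambda=\ZZ_p[[K_p]]$, with skew field of fractions $\mathcal Q$, and write $(-)^*=\Hom_\Lambda(-,\Lambda)$. A triangulation of $\Sh_K$ gives a bounded complex $C$ of finite free $\Lambda$-modules which computes completed homology, with $H^i(\Sh_K,\xi)=H^i\Hom_\Lambda(C,\xi)$. Let $M$ be the torsion free quotient of $H_d(C)$, and let $\bM=\bM(K^p)=M^{**}$. These do not depend on $K_p$, and $\bM/M$ has codimension $\geq2$. Galois groups and Hecke operators act on them on the right, by transposition.

Let $\Xi$ be the set of $\xi$ allowed in (R) for which the numbers $\langle\nu,\lambda\rangle$, $\nu\in W\mu$, are distinct and contain no three-term arithmetic progression. Since $W\mu$ lies on a sphere, this only removes finitely many hyperplanes. Let $H_\xi\subset\Hom_\Lambda(M,\xi)$ be the space of maps induced by classes in $H^d(\Sh_K,\xi)$. It is a subquotient of that cohomology group. By Matsushima's formula, it is a direct sum of Hecke eigenspaces $H_\xi[\pi]$.

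\begin{lem}\label{lem-dense}
The module $M$ embeds in $D(K_p)\otimes_\Lambda M$. An element of the latter which is killed by all the $H_\xi$, $\xi\in\Xi$, is zero.
\end{lem}

\begin{proof}
The map $H^d(C^*)\to M^*$ is bijective over $\mathcal Q$. So finitely many classes in $H^d(C^*)$ give an injection $M\to\Lambda^s$, and it remains injective over $D(K_p)$. Composing its coordinates with maps $\Lambda\to\xi$ gives elements of $H_\xi$. It thus suffices to show that a distribution which kills every $\xi\in\Xi$ is zero. After multiplication by a non-zero central element, it kills every algebraic representation. It is then zero, because algebraic functions are dense in locally analytic functions. Since $D(K_p)$ is a domain, the lemma follows.
\end{proof}

The next lemma is a variant of Nekov\'a\v r's semisimplicity criterion \cite{Nek}.

\begin{lem}\label{lem-typic}
If $\xi\in\Xi$ and $r_\pi$ is irreducible on every open subgroup of $\Gal_E$, then $H_\xi[\pi]$ is a direct sum of copies of $r_\pi|_{\Gal_E}$.
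\end{lem}

\begin{proof}
Write $r=r_\pi$ and $V=H_\xi[\pi]$. Let $\mathcal G$ be the Zariski closure of the image of $\Gal_E$ in $\GL(r\oplus V)$. By Eichler--Shimura and Chebotarev, each $g\in\mathcal G$ is annihilated on $V$ by its characteristic polynomial on $r$. Let $T\subset\mathcal G^\circ$ be a maximal torus. The Sen operator lies in the Lie algebra of $\mathcal G$, so the weights of $T$ on $r$ are distinct and contain no three-term progression. Thus $r$ is minuscule. The weights of $V$ occur in $r$, so every $\mathcal G^\circ$-constituent of $V$ is isomorphic to $r$.

Suppose that the unipotent radical of $\mathcal G^\circ$ is non-trivial. Its Lie algebra has constituents in $\End(r)$, hence has the weight zero. So $T$ commutes with a unipotent element $n\neq1$. For general $t\in T$, the element $tn$ then satisfies a separable polynomial, which is absurd. Hence $\mathcal G^\circ$ is reductive, and $V=r\otimes V'$ with $\mathcal G^\circ$ acting trivially on $V'$.

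Each component of $\mathcal G$ contains an element $g$ which normalizes $T$ and a Borel subgroup containing it. It commutes with the sum $\check\rho$ of the positive coroots. On $r$, the element $g\check\rho(x)$ has a single eigenvalue $\alpha x^b$ of top degree in $x$. If $\zeta$ is an eigenvalue of $g$ on $V'$, then $\zeta\alpha x^b$ must also be an eigenvalue on $r$, for all $x$. So $\zeta=1$, and $V'$ is trivial.
\end{proof}

\subsection{Extension of the Galois action}
Let $S$ consist of $S_0$, $p$ and the primes where $K^p$ is not hyperspecial. Let $\pi$ range over the eigensystems in the $H^d(\Sh_K,\xi)$, $\xi\in\Xi$. Let $\TT\subset\prod_\pi\overline\ZZ_p$ be the closure of the Hecke algebra away from $S$. It is a quotient of the closure of that algebra in $\End_{D(\Lambda)}(C)$, which is compact and semi-local. By Lemma~\ref{lem-dense}, it acts continuously on $M$.

\begin{thm}\label{thm-mid}
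The action of $\Gal_E$ on $\bM(K^p)$ extends canonically to a continuous action of $\Gamma$, compatible with change of level and with $G(\mA_f)$. Every $b\in\TT[\Gamma]$ with $r_\pi(b)=0$ for all $\pi$ acts by zero.
\end{thm}

\begin{proof}
By Chebotarev the traces of the $\rho_{\pi,j}$ lie in $\TT$. So $\psi=(\tr r_\pi)_\pi$ is a $\TT$-valued pseudocharacter of the maximal quotient $\Gamma_S$ of $\Gamma$ unramified outside $S$. The closed subalgebra $R$ generated by its values is Noetherian \cite{Che}. As in \cite{JP}, let $B^{\mathrm{pl}}$ be the Cayley--Hamilton quotient of $R[[\Gamma_S]]$. It is finite over $R$, and $\Gamma\to B^{\mathrm{pl}}$ is continuous \cite[Prop.~3.6]{WE}. Let $B\subset B^{\mathrm{pl}}$ be the image of $R[\Gal_E]$.

Let $\mathfrak G=\Gal_{E,S}$, let $\Delta$ be the intersection of its finitely many open subgroups of index $\leq N$, and let $J\subset R$ be as in Theorem~\ref{thm-rigid}. At a prime not containing $J$, the fibre of $B^{\mathrm{pl}}$ is central simple of degree $N$ \cite[Thm.~2.22]{Che}, and $B$ surjects onto it. By Nakayama's lemma,
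\begin{equation}\label{eq-J}
J^nB^{\mathrm{pl}}\subset B\quad\text{for some }n.
\end{equation}

By (R), the Sen polynomial of $\psi$ agrees on each $H_\xi[\pi]$ with $P$, for $\kappa=d/2$. By Lemma~\ref{lem-dense} they agree on $D(K_p)\otimes M$; this argument is due to \cite{DPS}. So Theorem~\ref{thm-rigid} applies to $M$. Hence every subquotient of $\bM$ killed by a power of $J$ has codimension $\geq2$. In particular $J$ kills no constituent of $\mathcal Q\otimes M$. By prime avoidance, some $h\in J^n$ acts invertibly on $\mathcal Q\otimes M$.

Suppose that $\pi$ does not vanish on $J$. Then $r_\pi|_\Delta$ is irreducible. Since its Hodge--Tate weights are distinct, Clifford theory shows that $r_\pi$ is irreducible on every open subgroup of $\Gal_E$. Now let $b\in\TT[\Gal_E]$ satisfy $r_\pi(b)=0$ for all $\pi$. By Lemma~\ref{lem-typic}, $hb$ kills every $H_\xi$. So $hb$ kills $M$, and hence so does $b$. Therefore $B$ acts on $\bM$, and $B^{\mathrm{pl}}[1/h]=B[1/h]$ acts on $\mathcal Q\otimes M$. This also proves the last assertion.

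Put $\bM'=\bM\cdot B^{\mathrm{pl}}\subset\mathcal Q\otimes M$. By \eqref{eq-J}, $\bM'/\bM$ is killed by $J^n$. Multiplication by $h$ identifies it with a subquotient of $\bM$, so it has codimension $\geq2$. Thus $\bM'^*=\bM^*$, and $\bM'\subset\bM^{**}=\bM$. So $\Gamma$ acts continuously on $\bM$.

Finally, the action of $B^{\mathrm{pl}}$ is determined by that of $B$, because $h$ is injective. To compare two levels, use one set $S$, one ring $R$ and one element $h$ for both. Any map between the two modules which commutes with $R[\Gal_E]$ then commutes with $\Gamma$.
\end{proof}

\section{Cohomology in all degrees}\label{sec-all}

\subsection{A vanishing result}
Fix a datum $(G_1,X_1)$ of Hodge type with a central isogeny $G_1^{\mathrm{der}}\to G^{\mathrm{der}}$ which identifies the adjoint data. Call a prime $q\neq p$ \emph{auxiliary} if $q\nmid2|\pi_1(G_1^{\mathrm{der}})|$ and both $G$ and $G_1$ split over $\QQ_q$. Let $I_q\subset G(\QQ_q)$ be an Iwahori subgroup and $I_q^+$ its pro-$q$ radical, so that $I_q/I_q^+=T(\FF_q)$ for a split maximal torus $T$. Choose a generator $\zeta$ of $\FF_q^\times$, and put
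\[
\delta_q=\prod_\nu([\nu(\zeta)]-1)\in\ZZ[T(\FF_q)],
\]
where $\nu$ runs through the non-zero elements $\alpha-w\alpha$, with $\alpha$ a coroot and $w\in W$.

\begin{prop}\label{prop-van}
For every neat $K^qI_q$, every $s$ and every $i\neq d$, the element $\delta_q^{d^2}$ kills $H^i(\Sh_{K^qI_q^+},\ZZ/p^s)$.
\end{prop}

That generic cohomology comes from the ordinary locus is the principle behind \cite{CS,Kos}. We need an annihilator which is uniform in $q$. We get it from Oort--Tate parameters, in the spirit of \cite{HR}.

\begin{proof}
By Poincar\'e duality we may assume $i<d$. Each component of $\Sh_{K^qI_q}$ has a finite Galois cover which is a component of a Shimura variety $\Sh_1$ for $G_1$, of Iwahori level at $q$. On this cover the $T(\FF_q)$-torsor comes from the corresponding torus of $G_1^{\mathrm{der}}$. By Hochschild--Serre and induction of modules, it suffices to show that $\delta_q^d$ kills $H^{<d}(\Sh_1,\mathcal L)$. Here $\mathcal L$ is the local system attached to a finite $\ZZ/p^s[\Theta]$-module, and $\Theta$ is a finite abelian group, to be chosen, which contains the $\FF_q$-points of the torus $T_1$ of $G_1$.

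Over $\QQ_q$ the symplectic representation of $G_1$ is a sum of minuscule representations. A general point of the alcove, with coordinates in $\ZZ_{(q)}$, defines a lattice chain $(L_i)$ in each of them. Each $L_i/L_{i+1}$ is a line, on which $T_1$ acts by a weight $\chi_i$. The construction of \cite[\S6.1]{KPZ}, applied to this point, gives a very good Hodge embedding. Its lattice is a direct sum of the $L_i$, each of which occurs up to scaling. By \cite[\S7.1]{KPZ}, the resulting normal integral model $\mathscr S$ has a local model diagram, given by the tensor-preserving trivializations of de Rham homology. It is finite over a Siegel moduli scheme, and it is proper \cite{MP}.

The projectors onto the $L_i$ and the inclusions $L_{i+1}\subset L_i$ are invariant tensors. They give isogenies $\mathscr A_{i+1}\to\mathscr A_i$ of degree $q$ between summands of the universal $q$-divisible group. Locally, let $a_i$ be the determinant of this isogeny on Lie algebras. By \cite{OT}, the torsor of generators of its kernel is \'etale locally given by $y_i^{q-1}=a_i$. We take $\Theta=\prod_i\FF_q^\times$, over one period of each chain, with $T_1(\FF_q)$ embedded by $(\chi_i)$.

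By smooth base change, we can now compute the stalks of the nearby cycles $R\Psi\mathcal L$ on the local model. Every Iwahori orbit in its special fibre contains a $T_1$-fixed point. This is indexed by an element $\tilde w$ of the extended affine Weyl group, with image $w\in W$, and there $\mathrm{Lie}\,\mathscr A_i=L_i/\tilde wL_i$. On a $T_1$-stable chart around this point, $a_i$ is an eigenfunction. Up to a common sign its weight is
\[
\det(L_i/\tilde wL_i)-\det(L_{i+1}/\tilde wL_{i+1})=\chi_i-w\chi_i .
\]

Suppose that $w\neq1$. Choose a coroot $\alpha$ with $\nu=\alpha-w^{-1}\alpha\neq0$. The action of $\mathbb G_m$ on the chart through $(q-1)\alpha$ lifts to the Kummer cover, with $y_i$ of weight $\pm\langle\chi_i,\nu\rangle$. The element $\zeta\in\mathbb G_m$ acts as the deck transformation $\nu(\zeta)^{\pm1}$. A connected group acts trivially on the stalk of an equivariant sheaf at a fixed point. So $[\nu(\zeta)]-1$ kills the stalks of all the $R^b\Psi\mathcal L$ there.

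Suppose that $w=1$. Modulo $q$, the map $L_{i+1}\to L_i$ is bijective on all weight lines but one. So it is bijective either on the Hodge filtration or on the Lie algebra. Each isogeny is thus \'etale or dual to an \'etale one, and the point is ordinary.

So $\delta_q$ kills each $R^b\Psi\mathcal L$ on the non-ordinary locus $Z$. The ordinary locus $O$ is affine, because the Hodge bundle is ample. Since $R\Psi\mathcal L[d]$ is perverse, Artin vanishing gives $H_c^{<d}(O,R\Psi\mathcal L)=0$. For $i<d$, the group $H^i(\Sh_1,\mathcal L)$ therefore embeds in $H^i(Z,R\Psi\mathcal L)$, which is killed by $\delta_q^{i+1}$.
\end{proof}

Call a smooth $\ZZ/p^s[G(\mA_f)]$-module $V$ \emph{negligible} if there is an $n$ such that $\delta_q^nV^{I_q^+}=0$ for almost all auxiliary $q$. Such modules form a Serre subcategory.

\begin{lem}\label{lem-prozero}
If $V$ is negligible, then each inverse system $\{H^i(K',V)\}_{K'}$, formed with corestriction maps over compact open subgroups, is pro-zero.
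\end{lem}

\begin{proof}
We may assume that $pV=0$. Given $K'$, choose a large auxiliary $q\equiv1\bmod p^b$ such that $K'=K'^qK'_q$ with $K'_q\supset I_q$. For $b\gg0$, the image of $\delta_q^n$ in $\FF_p[X_*(T)/p^b]$ is non-zero. The norm element $\sum_{t\in T(\FF_q)}[t]$ spans the socle of the principal block of $\FF_p[T(\FF_q)]$, so it is a multiple of $\delta_q^n$. It therefore kills $V^{I_q^+}$.

Consider the corestriction $V^{I_q^+}=R\Gamma(I_q^+,V)\to R\Gamma(I_q,V)$, in the derived category of $K'^q$-modules. Its source lies in degree $0$ and its target in degrees $\geq0$, so it is determined by its effect on $H^0$. That effect is the norm, so the map is zero. Hence corestriction from $K'^qI_q^+$ to $K'$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
Put
\[
\mathcal R_s=\varinjlim_KR\Gamma(\Sh_K,\ZZ/p^s),\qquad\Pi_s=\varinjlim_{K^p}\Hom_{\mathrm{cont}}(\bM(K^p),\ZZ/p^s).
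\]
By Theorem~\ref{thm-mid}, $\Pi_s$ is a smooth representation of $G(\mA_f)\times\Gamma$. Define $\Pi'_s$ in the same way, with $H_d(C)$ in place of $\bM$. There are natural $G(\mA_f)\times\Gal_E$-equivariant maps, compatible as $s$ varies,
\begin{equation}\label{eq-zigzag}
\mathcal R_s\to\tau_{\geq d}\mathcal R_s\leftarrow H^d(\mathcal R_s)[-d]\to\Pi'_s[-d]\leftarrow\Pi_s[-d].
\end{equation}

\begin{lem}\label{lem-negl}
The cones of the maps in \eqref{eq-zigzag} have negligible cohomology.
\end{lem}

\begin{proof}
Since $I_q^+$ is a pro-$q$ group, taking its invariants amounts to restricting the limits to levels $K^qI_q^+$. At such a level, work modulo modules killed by a power of $\delta_q$ bounded in terms of $d$. By Proposition~\ref{prop-van} and passage to the limit, $H_i(C)$ and $H^i(C^*)$ then vanish for $i\neq d$. This settles the first three maps. The universal coefficient spectral sequences also show that $H^d(C^*)\to H_d(C)^*$ and $H_d(C)\to H^d(C^*)^*$ become isomorphisms. The second map is the composite of $H_d(C)\to\bM$ with the dual of the first. So $H_d(C)\to\bM$ becomes an isomorphism too.
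\end{proof}

Let $(K',s)$ run through the pairs where $K'\subset K$ is open, normal and acts trivially on $A$, and $p^sA=0$. The projection formula gives isomorphisms, compatible with traces,
\[
R\Gamma(\Sh_K,A)\cong A\otimes^L_{\ZZ/p^s[K/K']}R\Gamma(K',\mathcal R_s).
\]
This complex has cohomology in degrees $[0,2d]$, as does $R\Gamma(K',\mathcal R_s)$. Define
\[
\Phi_{K',s}=\tau_{\geq0}\Bigl(A\otimes^L_{\ZZ/p^s[K/K']}\tau_{\leq2d}R\Gamma(K',\Pi_s[-d])\Bigr).
\]
The $\Pi_s$ are the torsion submodules of one divisible representation. Use an injective resolution of that representation, and functorial free resolutions of $A$. Then the $\Phi_{K',s}$ form an inverse system of bounded complexes of discrete $\Gamma$-modules, with transition maps given by corestriction.

By Lemmas~\ref{lem-prozero} and~\ref{lem-negl} and the Tor spectral sequence, \eqref{eq-zigzag} identifies this system, as a pro-object over $\Gal_E$, with the constant object $R\Gamma(\Sh_K,A)$. In particular its cohomology systems are essentially constant as abelian groups, hence as $\Gamma$-modules. Define
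\[
R\Gamma^{\mathrm{pl}}(\Sh_K,A)=R\varprojlim_{K',s}\Phi_{K',s},
\]
the derived limit being taken in discrete $\ZZ_p[\Gamma]$-modules. Essentially constant systems have no higher limits. So the restriction of this object to $\Gal_E$ is canonically $R\Gamma(\Sh_K,A)$. This proves (1).

The construction is functorial in $A$, and commutes with conjugation by $G(\mA_f)$ and with induction from open subgroups of $K$. Pull-backs and traces come from the maps $A\to\mathrm{Ind}\,A\to A$. This proves (2).

For (3), the same proof shows that we may restrict the system to those $K'$ which contain $K_\ell$. Define $\Pi_s^\ell$ like $\Pi_s$, using only levels with component $K_\ell$ at $\ell$. The map $\Pi_s^\ell\to R\Gamma(K_\ell,\Pi_s)$ is equivariant for $\Gamma$ and for the Hecke algebra at $\ell$. Its cone is negligible over $G(\mA_f^\ell)$, because both sides are related to $R\Gamma(K_\ell,\mathcal R_s)[d]$ by \eqref{eq-zigzag}. So we may compute $R\Gamma^{\mathrm{pl}}(\Sh_K,A)$ from $\Pi_s^\ell$. The relations in (3) hold in every $r_\pi$ with $\pi$ spherical at $\ell$. By Theorem~\ref{thm-mid} they hold on $\Pi_s^\ell$, and hence on $H^*(\Sh_K,A)$. \qed

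\begin{thebibliography}{DHKZ26}
\bibitem[AW13]{AW} K.~Ardakov and S.~Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).
\bibitem[BC08]{BC} L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem[CS17]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[Che14]{Che} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[CH13]{CH} G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).
\bibitem[DHKZ26]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
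\bibitem[DPS25]{DPS} G.~Dospinescu, V.~Pa\v sk\=unas and B.~Schraen, \emph{Infinitesimal characters in arithmetic families of automorphic forms}, Selecta Math. (2025).
\bibitem[HR12]{HR} T.~Haines and M.~Rapoport, \emph{Shimura varieties with $\Gamma_1(p)$-level via Hecke algebra isomorphisms: the Drinfeld case}, Ann. Sci. \'ENS 45 (2012).
\bibitem[JP26]{JP} Y.~Jiang and L.~Pan, \emph{Plectic Lie algebra action on Hilbert modular varieties}, arXiv:2609.34465.
\bibitem[KPZ24]{KPZ} M.~Kisin, G.~Pappas and R.~Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, arXiv:2409.03689.
\bibitem[Kos21]{Kos} T.~Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, preprint (2021).
\bibitem[Lab11]{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press (2011).
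\bibitem[Lee22]{Lee} S.~Y.~Lee, \emph{Semisimplicity of \'etale cohomology of certain Shimura varieties}, preprint (2022).
\bibitem[LH21]{LH1} S.~D.~Li-Huerta, \emph{The plectic conjecture over function fields}, arXiv:2106.05382.
\bibitem[LH22]{LH2} S.~D.~Li-Huerta, \emph{The plectic conjecture over local fields}, arXiv:2208.09962.
\bibitem[MP19]{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'ENS 52 (2019).
\bibitem[Nek18]{Nek} J.~Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'ENS 51 (2018).
\bibitem[NS16]{NS} J.~Nekov\'a\v r and A.~J.~Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. 664 (2016).
\bibitem[OT70]{OT} F.~Oort and J.~Tate, \emph{Group schemes of prime order}, Ann. Sci. \'ENS 3 (1970).
\bibitem[ST03]{ST} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
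\bibitem[Shi24]{Shin} S.~W.~Shin, \emph{Weak transfer from classical groups to general linear groups}, Essent. Number Theory 3 (2024).
\bibitem[Sor26]{Sor} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units}, arXiv:2602.08856.
\bibitem[Tat67]{Tate} J.~Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen), Springer (1967).
\bibitem[WE18]{WE} C.~Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).
\end{thebibliography}
\end{document}
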